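# The Hilbert–Mumford criterion for arbitrary good quotients

Claude

*Autonomous unpublished manuscript*

Let $G$ be a connected reductive complex group with maximal torus $T$, let $N$ be the normalizer of $T$, and let $X$ be a normal $G$-variety. For an open subset $U\subset X$ set
$$W(U):=\bigcap_{g\in G} g\cdot U .$$
If $X$ is projective and $U$ is the set of $T$-semistable points of an ample $G$-linearized line bundle, then the Hilbert–Mumford criterion identifies $W(U)$ with the set of $G$-semistable points. Many open sets with a good quotient do not come from a line bundle. Białynicki-Birula conjectured that the criterion persists for them: if $X$ is complete and $U$ is $N$-stable and $T$-maximal, then $W(U)$ is open and has a good quotient by $G$ (see [BB], Conjecture 12.1). An older conjecture, going back to [BB-So] and stated in [BB-Ś2] for smooth projective $X$, predicts that $W(U)/\!\!/G$ is complete whenever $U$ is $N$-stable and $U/\!\!/T$ is complete.

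These questions have been studied for $G=\mathrm{SL}_2$ ([BB-So], [BB-Ś2]), for sets defined by generalized moment functions ([BB-Ś1]) and for projective spaces ([BB-Ś3]). The most general result known to us is due to Hausen [Ha]. It assumes that $X$ is $\mathbb Q$-factorial and that $U$ is maximal among the sets whose quotient embeds into a toric variety.

Here we prove both conjectures, with quotients taken in the category of separated algebraic spaces. The first one holds without completeness of $X$ and without $N$-stability of $U$. It also holds for holomorphic actions on normal complex spaces. Two consequences are:

a) Every maximal open subset of a normal $G$-variety with a good quotient by $G$ has the form $W(U)$ with $U$ a $T$-maximal set.

b) An $N$-stable open set with a complete geometric quotient by $T$ gives a complete geometric quotient by $G$.

One tool comes from the work of Hausen and Heinzner [H-H], which builds on [H]. There an equivariant object is linearized on Stein pieces stable under a compact group, extended to their complexifications, and glued by uniqueness. The extension of a map is defined at a new point by translating that point back into the given open set. We use the first device to construct quotients (Section 2). The second resembles our use of translation by Borel subgroups to enlarge $U$ (Section 3).

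The conditions in Section 2 are modelled on $\Theta$-reductivity and S-completeness, which characterize algebraic good quotients by a theorem of Alper, Halpern-Leistner and Heinloth [A-HL-H]. The use of the product of the positive roots in Section 4 is suggested by the work of Ellingsrud and Strømme [E-S].

## 1. Formulation of the results

We treat two cases together. In the *algebraic case* $X$ is a normal complex variety with an algebraic $G$-action. In the *holomorphic case* $X$ is a normal complex space with a holomorphic $G$-action, and "Zariski closed" means analytic. Complex spaces are reduced, Hausdorff and second countable. Limits refer to the complex topology.

Let $H$ be $T$ or $G$. A *semistable quotient* of a holomorphic $H$-space $Y$ is an invariant, locally Stein holomorphic map $\pi\colon Y\to Y/\!\!/H$ onto a complex space with structure sheaf $(\pi_*\mathcal O_Y)^H$ (see [H-M-P]). A *good quotient* of an $H$-variety is an invariant affine morphism onto a separated algebraic space with the same condition on sheaves. The holomorphic map underlying a good quotient is a semistable quotient (see [L]).

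A *good $H$-set* is a Zariski open $H$-stable subset of $X$ which has a good quotient in the algebraic case, or a semistable quotient in the holomorphic case. An open subset of a good $H$-set is *saturated* if it is a union of fibres of the quotient map. A good $H$-set is *$H$-maximal* if it is not a proper saturated subset of another good $H$-set.

Finitely many Borel subgroups $B$ of $G$ contain $T$. For a good $T$-set $U$ we put
$$U^+:=\bigcap_{B\supset T} B\cdot U .$$
This is a Zariski open $T$-stable set containing $U$.

**Enlargement Theorem.** *If $U$ is a good $T$-set, then so is $U^+$, and $U$ is saturated in $U^+$. In particular, the complement of a $T$-maximal set is a finite union of Zariski closed sets, each stable under a Borel subgroup.*

Let $K$ be a maximal compact subgroup of $G$. The next result contains the first conjecture.

**Intersection Theorem.** *Let $U$ be a $T$-maximal set. Then $W(U)$ is a good $G$-set, and $W(U)=\bigcap_{k\in K}k\cdot U$. If $U$ is $N$-stable, then $W(U)$ is $T$-saturated in $U$.*

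The second conjecture is contained in the following result, which we prove in the algebraic case only.

**Completeness Theorem.** *Let $X$ be a normal $G$-variety and $U$ an $N$-stable good $T$-set with $U/\!\!/T$ complete. Then $W(U)$ is a good $G$-set and $W(U)/\!\!/G$ is complete (possibly empty).*

Recall that the closed $G$-orbit in a fibre of a good quotient is reached from any point of the fibre along a one-parameter subgroup, and that such a subgroup is conjugate into $T$. This yields the two consequences above.

**Corollary 1.** *Every $G$-maximal subset $V$ of a normal $G$-variety equals $W(U)$ for some $T$-maximal set $U$.*

*Proof.* The set $V$ is a good $T$-set. Since $X$ is noetherian, $V$ is saturated in some $T$-maximal set $U$. Then $V$ is $T$-saturated, hence $G$-saturated, in the good $G$-set $W(U)$. So $V=W(U)$. $\square$

**Corollary 2.** *If, in the Completeness Theorem, the quotient of $U$ by $T$ is geometric, then so is the quotient of $W(U)$ by $G$.*

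*Proof.* All $T$-orbits are closed in $U$, so all $G$-orbits are closed in $W(U)$. $\square$

We shall use the following known reduction theorem: *a $G$-stable good $T$-set is a good $G$-set.* See [BB-Ś4] for the algebraic case and [H-M-P] for the holomorphic case.

## 2. Quotients by complexification

In this section $Y$ is a holomorphic $T$-space and $T_c$ is the maximal compact subgroup of $T$. For a one-parameter subgroup $\lambda\colon\mathbb C^*\to T$ we write $\lambda(0)y$ and $\lambda(\infty)y$ for the limits of $\lambda(t)y$, when they exist. They are fixed by $\lambda$.

A semistable quotient $\pi\colon Y\to Y/\!\!/T$ has the following standard properties (see [H], in particular 5.4 and 6.2, and [Sn]).

**(1)** Every point of $Y/\!\!/T$ has a neighbourhood whose preimage is a closed $T$-subspace of a saturated open subset of a $T$-module.

**(2)** Each fibre contains exactly one closed orbit, which is reached from every point of the fibre along a one-parameter subgroup. The image of a closed $T$-stable set is closed.

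So an open $T$-stable subset is saturated if and only if it contains every limit $\lambda(0)y\in Y$ of each of its points $y$. Moreover, if $Tz$ is closed and $\pi(y_n)\to\pi(z)$, then $t_ny_n\to z$ for suitable $t_n\in T$. We count these two consequences as part of (2).

Let $S\subset T$ be a subtorus. A sequence $(t_n)$ in $S$ is *$S$-divergent* if $\chi(t_n)$ tends to $0$ or $\infty$ for every character $\chi$ of $T$ which is nontrivial on $S$.

**(3)** Every sequence in $T$ has a subsequence of the form $s_n\tau_n$, where $(\tau_n)$ converges and $(s_n)$ is $S$-divergent for some subtorus $S$.

Indeed, pass to a subsequence along which every character converges in $\mathbb P^1$. The characters with limit in $\mathbb C^*$ form a saturated sublattice. Let $S$ be their common kernel. The sequence converges in $T/S$, and $T\cong S\times T/S$.

Given an $S$-divergent sequence $(t_n)$ and a finite set $F$ of characters, we call $\lambda\colon\mathbb C^*\to S$ *adapted to $F$* if, for $\chi\in F$, we have $\langle\chi,\lambda\rangle>0$ when $\chi(t_n)\to0$ and $\langle\chi,\lambda\rangle<0$ when $\chi(t_n)\to\infty$. Such $\lambda$ exist: approximate $-\log|t_n|$, for large $n$, by a rational vector. A statement holds for *well adapted* $\lambda$ if it holds for all $\lambda$ adapted to some finite set.

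Consider the following conditions on $Y$. In each of them $x_n\to x$ is a convergent sequence in $Y$.

**(A)** If $\lambda_n(0)x_n$ exists in $Y$ for all $n$, then $\lambda_n(0)x$ exists in $Y$ for almost all $n$. If moreover all $\lambda_n$ fix $x$, then $\lambda_n(t)x_n\to x$ uniformly for $0<|t|\le1$.

**(B)** If $(t_n)$ is $S$-divergent and $t_nx_n\to y\in Y$, then for well adapted $\lambda$ the limits $\lambda(0)x$ and $\lambda(\infty)y$ exist in $Y$, coincide, and are fixed by $S$.

**(C)** If a subtorus $S$ fixes $x$, and $\xi_n\in i\,\mathrm{Lie}(S\cap T_c)$ satisfy $\exp(\xi_n)x_n\to x$, then $\exp(\theta\xi_n)x_n\to x$ uniformly for $0\le\theta\le1$.

**Existence Lemma.** *$Y$ has a semistable quotient if and only if it satisfies* (A), (B) *and* (C).

*Proof.* Suppose that the quotient $\pi$ exists. In (B) we have $\pi(x)=\pi(y)$. So in all three conditions we may compute in a $T$-module as in (1), with a $T_c$-invariant hermitian norm.

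For large $n$ every weight occurring in $x$ occurs in $x_n$, which gives the first part of (A). The second part follows from $\|\lambda_n(t)(x_n-x)\|\le\|x_n-x\|$. In (B) the weight components satisfy
$$x_\chi=0\ \text{ if }\chi(t_n)\to\infty,\qquad y_\chi=0\ \text{ if }\chi(t_n)\to0,\qquad x_\chi=y_\chi\ \text{ if }\chi|S=1 .$$
So (B) holds for $\lambda$ adapted to the weights of the module. Condition (C) follows from the convexity of $\theta\mapsto\|\exp(\theta\xi_n)(x_n-x)\|^2$.

Now assume (A), (B) and (C). Call $z\in Y$ *minimal* if every limit $\lambda(0)z$ which exists in $Y$ equals $z$. From (3) and (B) we obtain:

**(4)** Let $z$ be minimal, $x_n\to z$ and $t_nx_n\to y$. Then, along a subsequence, $t_n=s_n\tau_n$, where $\tau_n\to\tau$ and the $s_n$ lie in a subtorus fixing $z$. If $y$ is minimal too, then $y=\tau z$.

*Step 1: a chart at a minimal point $z$.* Let $S$ be the largest subtorus fixing $z$. By (4) the complex subgroup $T_z/S$ of $T/S$ is compact, hence finite. Thus $T_z=(T_z\cap T_c)\cdot S$, and the orbit $T_cz$ is totally real.

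Patching squared distances in local embeddings, we find a strictly plurisubharmonic function $\rho\ge0$ near $T_cz$ with zero set $T_cz$. We average it over $T_c$. A small sublevel set $\Omega$ is then a $T_c$-stable Stein neighbourhood of $z$.

By the Complexification Theorem ([H], 6.6, and [H-H]), $\Omega$ is an open subset of a Stein $T$-space $E=T\cdot\Omega$, and the inclusion $\Omega\subset Y$ extends to an equivariant holomorphic map $\phi\colon E\to Y$. This map is locally biholomorphic. Uniqueness of path lifting gives:

**(5)** A path in $E$ which starts in $\Omega$, and whose image under $\phi$ stays in $\Omega$, stays in $\Omega$.

Since $\phi$ has discrete fibres, a subtorus fixing $z$ in $Y$ fixes it in $E$. Hence $z$ has the same isotropy group in $E$ and in $Y$, and $z$ is minimal in $E$. So its orbit is closed in $E$. Let $p\colon E\to E/\!\!/T$ be the quotient.

*Step 2: $\phi$ is injective over a neighbourhood of $p(z)$.* Otherwise (2) provides $e_n\to z$ and $f_n\to z$ in $E$, and $t_n\in T$, with
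$$e_n\ne t_nf_n,\qquad \phi(e_n)=\phi(t_nf_n).$$
By (4) we may write $t_n=\exp(\xi_n)k_n\tau_n$ with $\xi_n\in i\,\mathrm{Lie}(S\cap T_c)$, $k_n\in S\cap T_c$ and $\tau_n\to\tau\in T_z$. Replacing $f_n$ by $k_n\tau_nf_n$, we may assume that $t_n=\exp(\xi_n)$.

By (C), for large $n$ the path $\exp(\theta\xi_n)\phi(f_n)$ stays in $\Omega$. So $t_nf_n\in\Omega$ by (5). Since $e_n\in\Omega$ and $\phi$ is injective on $\Omega$, this is a contradiction.

*Step 3: over a neighbourhood of $p(z)$, the limit $\lambda(0)e$ exists in $E$ whenever $\lambda(0)\phi(e)$ exists in $Y$.* Otherwise, by (2), there are counterexamples $(e_n,\lambda_n)$ with $e_n\to z$. By (A) and minimality, almost all $\lambda_n$ fix $z$. By the second part of (A), for large $n$ the points $\lambda_n(t)\phi(e_n)$ with $0<|t|\le1$ lie in a compact subset of $\Omega$. Then (5) shows that $\lambda_n(0)e_n$ exists in $E$, a contradiction.

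*Step 4: gluing.* By Steps 2 and 3, each minimal point $z$ has a $T$-stable Stein neighbourhood $Y_z\subset Y$ which contains all limits $\lambda(0)y\in Y$ of its points.

Passing to a nontrivial limit increases the dimension of the largest subtorus fixing a point. So every point leads to a minimal one in finitely many steps, and the open $T$-stable sets $Y_z$ cover $Y$. By (2), $Y_z\cap Y_{z'}$ is saturated in both sets. Hence the quotients $Y_z/\!\!/T$ glue to a possibly non-Hausdorff complex space, which receives a map $\pi$ from $Y$.

Suppose that a sequence $\pi(x_n)$ has two limits. They are images of minimal points $z$ and $z'$, and by (2) we may assume that $x_n\to z$ and $t_nx_n\to z'$. Then $z'\in Tz$ by (4). So the glued space is Hausdorff, and $\pi$ is a semistable quotient. $\square$

**Algebraization Lemma.** *A normal $T$-variety $Y$ with a semistable quotient $\pi$ has a good quotient, and the quotient space is a variety.*

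*Proof.* By Sumihiro's theorem [Su], $Y$ is covered by finitely many affine open $T$-stable sets $Y_i$. Let $Tz$ be a closed orbit, say in $Y_0$, and put $D:=Y\setminus Y_0$. The set $D':=\pi^{-1}(\pi(D))$ is closed in the complex topology and does not contain $z$.

A point $y$ lies in $D'$ if and only if, for some $i$, it lies in $Y_i$ and the closure of $Ty$ in $Y_i$ meets $D$. For fixed $i$ this is a Zariski closed condition on $y\in Y_i$. So $D'$ is constructible, and hence Zariski closed.

Choose $f\in\mathcal O(Y_0)^T$ vanishing on $D'\cap Y_0$ with $f(z)\ne0$. The affine set $\{f\ne0\}$ contains the closure in $Y$ of each of its orbits, so it is saturated. Finitely many such sets cover $Y$. Their affine quotients glue to a prevariety, which is separated because its complex space $Y/\!\!/T$ is Hausdorff. $\square$

## 3. Translation by Borel subgroups

Let $U\subset X$ be a good $T$-set. For a connected complex subgroup $H\subset G$ and $x\in X$, the set $\{h\in H;\ hx\in U\}$ is Zariski open in $H$. So it is empty or dense.

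The centralizer $L$ of a subtorus of $T$ is connected and reductive. By a Borel subgroup of $L$ we always mean one containing $T$. Every Borel subgroup $B\supset T$ of $G$ contains a Borel subgroup of $L$.

If $L$ is the centralizer of $\lambda$, we write $R$ and $R^-$ for the groups of all $u\in G$ such that $\lambda(t)u\lambda(t)^{-1}\to1$ for $t\to0$ and $t\to\infty$, respectively. For a Borel subgroup $B'$ of $L$, both $RB'$ and $R^-B'$ are Borel subgroups of $G$. For $u\in R$ and $l\in L$ we have
$$\lambda(0)(ulx)=l\cdot\lambda(0)x , \tag{6}$$
and one side exists in $X$ if and only if the other does. The same holds for $R^-$ and $\lambda(\infty)$.

**Translation Lemma.** *Let $(t_n)$ be $S$-divergent and let $L$ be the centralizer of $S$. Suppose that $x_n\to x$ and $t_nx_n\to y$ with $x,y\in U^+$. Then for well adapted $\lambda$ the limits $\lambda(0)x$ and $\lambda(\infty)y$ exist in $X$ and are equal to an $S$-fixed point $z$. Moreover, $B'z$ meets $U$ for every Borel subgroup $B'$ of $L$.*

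*Proof.* All $\lambda$ adapted to the roots of $G$ have centralizer $L$ and define the same groups $R$ and $R^-$. Fix $B'$. Since $x,y\in U^+$, each of the conditions
$$ulx\in U,\qquad u'ly\in U$$
defines a dense open set of triples $(u,u',l)\in R\times R^-\times B'$. Choose a triple satisfying both, and set
$$g_n:=u\,(t_n^{-1}u't_n)\,l .$$
We have $t_n^{-1}u't_n\to1$ and $t_nut_n^{-1}\to1$, and $l$ commutes with $t_n$. Therefore
$$g_nx_n\to ulx,\qquad t_ng_nx_n=(t_nut_n^{-1})\,u'l\,t_nx_n\to u'ly .$$
Both limits lie in $U$. By (B) for $U$, for well adapted $\lambda$ the limits $\lambda(0)(ulx)$ and $\lambda(\infty)(u'ly)$ are equal to an $S$-fixed point $z'\in U$. By (6),
$$\lambda(0)x=\lambda(\infty)y=l^{-1}z'=:z ,$$
and $lz\in U$. There are only finitely many $B'$, so well adapted $\lambda$ serve for all of them at once. $\square$

**Lemma 1.** *Let $z\in X$ be fixed by a subtorus $S$ with centralizer $L$. Then $z\in U^+$ if and only if $B'z$ meets $U$ for every Borel subgroup $B'$ of $L$.*

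*Proof.* The condition is sufficient because each $B\supset T$ contains some $B'$. Conversely, choose $\lambda\colon\mathbb C^*\to S$ with centralizer $L$. Apply the Translation Lemma to the torus $\lambda(\mathbb C^*)$, with $t_n=\lambda(1/n)$ and $x_n=x=y=z$. $\square$

**Proposition 1.** *The space $U^+$ satisfies* (A), (B) *and* (C). *If $x\in U$ and $\lambda(0)x$ exists in $U^+$, then $\lambda(0)x\in U$.*

*Proof.* Condition (B) follows from the Translation Lemma and Lemma 1. For (C), Lemma 1 gives an element $l$ centralizing $S$ with $lx\in U$. Apply (C) for $U$ to the sequence $lx_n$ and translate back.

For (A), put $z_n:=\lambda_n(0)x_n\in U^+$. Splitting the sequence into finitely many subsequences, we may assume that all $\lambda_n$ define the same groups $L$ and $R$. Fix a Borel subgroup $B'$ of $L$. By Lemma 1 and Baire's theorem there is $(u,l)\in R\times B'$ with
$$ulx\in U\qquad\text{and}\qquad lz_n\in U\ \text{ for all }n .$$
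Now $ulx_n\to ulx$, and $\lambda_n(0)(ulx_n)=lz_n$ by (6). So (A) for $U$ shows that, for almost all $n$, the limit $\lambda_n(0)x$ exists and $l\cdot\lambda_n(0)x\in U$. This holds for each $B'$, so $\lambda_n(0)x\in U^+$ for almost all $n$ by Lemma 1.

If all $\lambda_n$ fix $x$, then Lemma 1 allows us to take $u=1$. The second part of (A) for $U$, applied to $lx_n$, then gives the second part for $U^+$.

Finally, let $x\in U$ and $z=\lambda(0)x\in U^+$. By Lemma 1 there are $l_n\to1$ in the centralizer of $\lambda$ with $l_nz\in U$. Since $l_nx\to x$ and $\lambda(0)(l_nx)=l_nz$, condition (A) for $U$ yields $z\in U$. $\square$

**Proposition 2.** *Assume that $U$ is $N$-stable and $U=U^+$.*

i) *$W(U)$ is Zariski open and equals $\bigcap_{k\in K}kU$.*

ii) *If $z$ is fixed by a subtorus $S$ with centralizer $L$, and $Lz\subset U$, then $z\in W(U)$.*

iii) *$W(U)$ is saturated in $U$.*

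*Proof.* i) For $B\supset T$ set $A_B:=X\setminus BU$. These sets are Zariski closed and $B$-stable. Their union is $X\setminus U$, and $N$ permutes them transitively. Since $G=KB$, we get
$$X\setminus W(U)=G\cdot A_B=K\cdot A_B\subset K\cdot(X\setminus U)\subset X\setminus W(U).$$
This set is the image of the proper map $G\times_BA_B\to X$, so it is Zariski closed.

ii) Choose $\lambda\colon\mathbb C^*\to S$ with centralizer $L$. Suppose that $gz\notin U$, so that $gz\in A_B$ for some $B$. By the Bruhat decomposition, $g=bnul$ with $b\in B$, $n\in N$, $u\in R$ and $l\in L$. Then $nulz\in A_B$, and hence $ulz\notin U$. But $\lambda(0)(ulz)=lz\in U$, and $U$ is open and $T$-stable. This is a contradiction.

iii) Let $x\in W(U)$ and $z=\lambda(0)x\in U$, and let $L$ be the centralizer of $\lambda$. Given $l\in L$, choose $l_n\to l$ in $L$ with $l_nz\in U$. We have $l_nx\to lx\in U$, so (A) gives $lz\in U$. Thus $Lz\subset U$, and $z\in W(U)$ by ii). $\square$

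## 4. Specialization of orbits

In this section everything is algebraic and cohomology has rational coefficients. Fix a Borel subgroup $B\supset T$. Let $\delta\in H^*_T(\mathrm{pt})$ be the product of the positive roots.

**Lemma 2.** *The class $\delta$ is nonzero in $H^*_T(O)$ for every homogeneous $G$-space $O$. It is zero in $H_T^*\big(G/B\setminus(G/B)^T\big)$.*

*Proof.* The pullback of $\delta$ to $H_T^*(G)\cong H^*(G/B)$ is, up to sign, the Euler class of $G/B$. This is not zero, and the first claim follows.

The equivariant class of a $T$-fixed point of $G/B$ restricts to $\pm\delta$ at that point and to $0$ at the other fixed points. Restriction to the fixed points is injective on $H_T^*(G/B)$. So $\delta$ is a signed sum of the classes of the fixed points, which gives the second claim. $\square$

We need the following theorem of Deligne ([D], Proposition 8.2.7). *Let $D'\to D\to Y$ be morphisms, where $Y$ is smooth, $D$ is complete, $D'$ is smooth and complete, and $D'\to D$ is surjective. Then a class in $H^*(Y)$ which vanishes on $D'$ vanishes on $D$.*

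**Specialization Lemma.** *Let $Z$ be an irreducible $G$-variety, not necessarily normal, with an invariant morphism to a smooth complete curve $C$. Let $V\subset Z$ be an $N$-stable open set whose good quotient by $T$ exists and is a complete variety. Let $A\subset Z\setminus V$ be closed and $B$-stable.*

*Assume that, for all $c\in C$ outside a countable set, the fibre $Z_c$ contains a dense $G$-orbit $O_c\subset V$, and that no point of $O_c$ has a limit in $V$ along a nontrivial one-parameter subgroup of $T$. Then no fibre $Z_{c_0}$ is contained in $G\cdot A$.*

*Proof.* Cover $V/\!\!/T$ by finitely many affine open sets and embed their preimages into $T$-modules. Choose a character $\chi$ which lies in no proper subspace spanned by weights of these modules.

Let $V'\subset V$ be the open set of points which are $\chi$-semistable over $V/\!\!/T$. By the choice of $\chi$, all of them are $\chi$-stable. So $T$ acts properly on $V'$, and $V'/T$ is projective over $V/\!\!/T$ (see [K], Section 2). By the numerical criterion, $V'$ contains the orbits $O_c$.

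Thus $[V'/T]$ is an irreducible proper Deligne–Mumford stack. By Chow's lemma ([D-M], Theorem 4.12) and resolution of singularities, it is the image of a generically finite morphism from a smooth irreducible projective variety $Y$. This morphism amounts to a principal $T$-bundle $\widetilde Y\to Y$ and a proper equivariant surjection $f\colon\widetilde Y\to V'$. We obtain a class $\delta\in H^*(Y)=H_T^*(\widetilde Y)$ and a surjective morphism $Y\to C$.

For $c$ outside a countable set, $Y_c$ is smooth and $f^{-1}(O_c)\to O_c$ is a proper surjection of manifolds of equal dimension. The Gysin map shows that it induces an injection in equivariant cohomology. So Lemma 2 gives
$$\delta|Y_c\ne0 . \tag{7}$$

Suppose now that $Z_{c_0}\subset G\cdot A$. Consider the closed $T$-stable set
$$I:=\{(y,gB)\in\widetilde Y_{c_0}\times G/B;\ g^{-1}f(y)\in A\}.$$
It maps onto $\widetilde Y_{c_0}$. Hence $I/T$ is complete and maps onto $Y_{c_0}$.

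Since $f(y)\in V$ and $V$ is $N$-stable, the projection $I\to G/B$ avoids the $T$-fixed points. By Lemma 2, $\delta$ vanishes on $I/T$, and therefore on a resolution of $I/T$. Deligne's theorem gives $\delta|Y_{c_0}=0$. As $Y\to C$ is proper, $\delta$ then vanishes on $Y_c$ for all $c$ near $c_0$. This contradicts (7). $\square$

## 5. Proof of the Theorems

*Proof of the Enlargement Theorem.* By Proposition 1 and the Existence Lemma, $U^+$ has a semistable quotient. In the algebraic case it has a good quotient by the Algebraization Lemma. The last statement of Proposition 1 says that $U$ is saturated in $U^+$.

If $U$ is $T$-maximal, it follows that $U=U^+$. So $X\setminus U$ is the union of the sets $X\setminus BU$. $\square$

*Proof of the Intersection Theorem.* Put $U_1:=\bigcap_{n\in N}nU$. This is a finite intersection of good $T$-sets. Conditions (A), (B) and (C) pass to finite intersections, so $U_1$ is a good $T$-set by Section 2. Since $(nU)^+=nU^+=nU$, we have $U_1^+=U_1$. Clearly $W(U_1)=W(U)$.

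By Proposition 2, $W(U)$ is Zariski open and saturated in $U_1$. So it is a good $T$-set, and by the reduction theorem it is a good $G$-set. If $U$ is $N$-stable, then $U_1=U$, which gives the assertion on saturation.

Finally, we may choose $K$ to contain $T_c$, and then $K$ contains representatives of $N/T$. Hence $\bigcap_k kU=\bigcap_k kU_1=W(U)$ by Proposition 2. For an arbitrary maximal compact subgroup $K$, use $G=KB$ once more: every point of $X\setminus W(U)$ lies in $K\cdot(X\setminus BU)$ for some $B\supset T$, because $U=U^+$. So the formula holds for every $K$. $\square$

*Proof of the Completeness Theorem.* We may assume that $U$ is not empty. As $U/\!\!/T$ is complete and $X$ is irreducible, $U$ is $T$-maximal. Hence $U=U^+$, and $W:=W(U)$ has a good quotient $q\colon W\to M$. By the Algebraization Lemma, $U/\!\!/T$ is a variety.

Suppose that $M$ is not complete. Then it contains a closed irreducible curve $\Gamma$ which is not complete. Let $S\subset T$ be a subtorus of maximal dimension such that $q(W^S)\cap\Gamma$ is infinite, and let $L$ be its centralizer.

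Choose a smooth curve $C^\circ$ and a morphism $x\colon C^\circ\to W^S$ such that $q\circ x$ maps $C^\circ$ dominantly to $\Gamma$. Let $C$ be the smooth completion of $C^\circ$. There is a point $c_0\in C$ over which $q\circ x$ does not extend. Define
$$Z:=\overline{\{(l\,x(c),c);\ l\in L,\ c\in C^\circ\}}\subset X^S\times C,\qquad V:=Z\cap(U\times C).$$
Fix a Borel subgroup $B'$ of $L$ and set
$$A:=\{(y,c)\in Z;\ B'y\cap U=\emptyset\}.$$
We check the assumptions of the Specialization Lemma for the group $L/S$ and its maximal torus $T/S$.

The set $V$ is stable under $N\cap L$. Its quotient is a closed subvariety of $U/\!\!/T\times C$, hence complete. For all but finitely many $c$, the orbit $O_c:=L\,x(c)\times\{c\}$ is dense in $Z_c$, and it lies in $V$.

There are only countably many subtori of $T$. By the choice of $S$, for $c$ outside a countable set the point $q(x(c))$ lies in no set $q(W^{S'})$ with $S'$ a subtorus strictly containing $S$. Take such a $c$. Let $y\in L\,x(c)$, and suppose that $\lambda(0)y$ exists in $U$. By Proposition 2 iii) this limit lies in $W$. It is fixed by $S\cdot\lambda(\mathbb C^*)$, and $q$ maps it to $q(x(c))$. So $\lambda(\mathbb C^*)\subset S$, as required.

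The Specialization Lemma now gives a point $(w,c_0)\in Z$ outside $L\cdot A$. Thus $B'lw$ meets $U$ for every $l\in L$. Since $U$ is $N$-stable, the same holds for every Borel subgroup of $L$ in place of $B'$. By Lemma 1 we get $Lw\subset U^+=U$, and Proposition 2 ii) gives $w\in W$.

Consequently $(q(w),c_0)$ lies in the closure of the graph of $q\circ x$ in $M\times C$. This closure is a separated curve mapping birationally to the smooth curve $C$, so it is isomorphic to an open subset of $C$. That subset contains $c_0$. Hence $q\circ x$ extends over $c_0$, which is a contradiction. $\square$
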